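\documentclass{amsart}
\usepackage{amsfonts, amssymb}
\theoremstyle{plain}
 \newtheorem{thm}{Theorem}[section]
 \newtheorem{lem}[thm]{Lemma}
 \newtheorem{prop}[thm]{Proposition}
 \newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
 \newtheorem{defn}{Definition}[section]
\theoremstyle{remark}
 \newtheorem{rem}{Remark}[section]

\newcommand{\A}{\mathbb{A}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Iso}{\operatorname{Iso}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\Opp}{\operatorname{Opp}}
\newcommand{\Prob}{\operatorname{Prob}}
\newcommand{\pr}{\operatorname{proj}}
\newcommand{\act}{\curvearrowright}

\begin{document}
\title[Orbit equivalence rigidity for exotic lattices]{Orbit equivalence rigidity for ergodic actions \\ of lattices on exotic affine buildings}
\author{Claude}
\date{Autonomous unpublished manuscript}

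\begin{abstract}
We prove that a cocompact lattice on an exotic affine building is superrigid for measure equivalence, and that all of its ergodic, essentially free, probability-measure-preserving actions are superrigid for orbit equivalence. The proof rests on two results. Every measure equivalence coupling between lattices on irreducible affine buildings of dimension at least two maps equivariantly to the set of isomorphisms between the buildings. An exotic building with a cocompact lattice has a discrete automorphism group.
\end{abstract}

\maketitle

\section{Introduction}\label{sec-int}

Kida \cite{kida-oer} proved that every ergodic standard action of a mapping class group of higher complexity is essentially determined by its orbits. An orbit equivalence gives a coupling of two groups, the coupling maps equivariantly to a countable group, and the fibre of this map over a single point is a conjugacy between actions of finite index subgroups. We carry this argument over to lattices on exotic affine buildings, for which neither a curve complex nor an ambient algebraic group is available. Groups called {\it discrete} are countable. An action is called {\it standard} if it is essentially free and preserves a probability measure on a standard Borel space.

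We first recall the equivalence relations to be compared.

\begin{defn}
Let $\Gamma_1\act Z_1$ and $\Gamma_2\act Z_2$ be ergodic standard actions. They are {\it conjugate} if some isomorphism of measure spaces $Z_1\to Z_2$ is equivariant for some isomorphism $\Gamma_1\to\Gamma_2$. They are {\it orbit equivalent (OE)} if their orbit equivalence relations are isomorphic. They are {\it weakly orbit equivalent (WOE)} if these relations become isomorphic after restriction to sets of positive measure.
\end{defn}

\begin{defn}
An {\it ME coupling} of discrete groups $\Gamma$ and $\Lambda$ is a non-zero standard $\sigma$-finite measure space $(\Omega,m)$ with a measure-preserving action of $\Gamma\times\Lambda$, such that each of the two groups acts freely with a fundamental domain of finite measure. If there is one, the groups are {\it measure equivalent (ME)}.
\end{defn}

All ergodic standard actions of infinite amenable groups are OE \cite{ow}. At the other extreme lies the following property.

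\begin{defn}
Two ergodic standard actions $\Gamma_i\act Z_i$ are {\it virtually conjugate} if there are finite normal subgroups $N_i<\Gamma_i$ such that the actions $\Gamma_i/N_i\act Z_i/N_i$ are induced from conjugate actions of finite index subgroups. An ergodic standard action is {\it OE superrigid} if it is virtually conjugate to every ergodic standard action of a discrete group that is WOE to it.
\end{defn}

Furman \cite{furman1, furman2} showed that a group ME to a lattice in a simple Lie group of higher rank is, up to finite groups, a lattice in the same Lie group. He deduced OE superrigidity for many actions. His proof depends on Zimmer's cocycle superrigidity theorem \cite{zimmer}. Later rigidity theorems, such as those for products \cite{ms}, mapping class groups \cite{kida-mer} and $\operatorname{Out}(F_N)$ \cite{gh}, use negative curvature and commuting subgroups instead.

Throughout the paper, a {\it building} $X$ is a thick, locally finite, irreducible affine building of dimension at least two, with its complete system of apartments. Its maximal simplices are called {\it alcoves}. A {\it lattice on $X$} is a discrete subgroup $\Gamma$ of the group $\Aut(X)$ of simplicial automorphisms such that $\sum_A|\Gamma_A|^{-1}<\infty$, where $A$ runs over representatives of the orbits of alcoves. Such a group is a lattice in $\Aut(X)$, and all other lattices in $\Aut(X)$ are then lattices on $X$. We call $X$ {\it exotic} if it is not the Bruhat--Tits building of an algebraic group over a local field.

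By the classification of Bruhat and Tits \cite{weiss}, exotic buildings have type $\tilde A_2$, $\tilde C_2$ or $\tilde G_2$. Many of them have cocompact lattices; see \cite{cmsz, radu, tw}. These lattices share several properties of arithmetic groups of higher rank. They have property (T) \cite{pansu, zuk, opp} and are quasi-isometrically rigid \cite{kl, kw}. In type $\tilde A_2$ they satisfy the normal subgroup theorem \cite{bfl}, although they have no infinite linear quotient \cite{bcl}. To our knowledge, the measure equivalence class has not been determined for any of them. Our main result determines it for all of them.

\begin{thm}\label{thm-main}
Let $\Gamma$ be a cocompact lattice on an exotic building. Then every ergodic standard action of $\Gamma$ is OE superrigid. Moreover, if a discrete group $\Lambda$ is ME to $\Gamma$, then the quotient of $\Lambda$ by some finite normal subgroup is commensurable with $\Gamma$.
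\end{thm}

An action is {\it aperiodic} if its restriction to each finite index subgroup is ergodic. In this case the finite ambiguities disappear.

\begin{thm}\label{thm-aper}
Let $\Gamma$ be as in Theorem \ref{thm-main}. If an aperiodic standard action of $\Gamma$ is OE to a standard action of a discrete group, then the two actions are conjugate.
\end{thm}

The equivariant map is supplied by the next theorem. It requires neither cocompactness nor an integrability condition. We write $\Iso(X,X')$ for the set of simplicial isomorphisms $X\to X'$.

\begin{thm}\label{thm-taut}
Let $\Gamma$ and $\Gamma'$ be lattices on buildings $X$ and $X'$, and let $\Omega$ be an ME coupling of $\Gamma$ and $\Gamma'$. Then there is an essentially unique Borel map $\Phi\colon\Omega\to\Iso(X,X')$ such that
\[\Phi((\gamma,\gamma')\omega)=\gamma'\Phi(\omega)\gamma^{-1}\]
for all $(\gamma,\gamma')\in\Gamma\times\Gamma'$ and a.e.\ $\omega$. In particular, $\Gamma$ and $\Gamma'$ are ME if and only if $X$ and $X'$ are isomorphic.
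\end{thm}

\begin{thm}\label{thm-me}
Let $\Gamma$ be a lattice on a building $X$. A discrete group is ME to $\Gamma$ if and only if it maps onto a lattice on $X$ with finite kernel.
\end{thm}

For Bruhat--Tits buildings, these two theorems can also be approached through algebraic superrigidity; their interest lies in the exotic case. To pass to a fibre we need the target of $\Phi$ to be countable, which is the content of our last theorem.

\begin{thm}\label{thm-disc}
If an exotic building $X$ has a cocompact lattice, then $\Aut(X)$ is discrete.
\end{thm}

\begin{rem}
Whether an exotic $\tilde A_2$-building can have a non-discrete vertex-transitive automorphism group is a question that Radu \cite{radu} attributes to Steger. Radu proved discreteness in type $\tilde A_2$ for panel-transitive buildings, and for certain vertex-transitive ones. Theorem \ref{thm-disc} needs no transitivity and covers all three types. It does not address buildings without a lattice.
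\end{rem}

Several of our tools come from earlier work. The measure in Section \ref{sec-meas} is a prouniform measure in the sense of Bader, Furman and L\'ecureux \cite{bfl}. The action of the Weyl group on boundary maps is an idea of Bader and Furman \cite{bf}. Groups of projectivities serve as substitutes for Levi subgroups in the work of Leeb \cite{leeb} and of Bader, Caprace and L\'ecureux \cite{bcl}. Boundary maps into $\tilde A_2$-buildings, for actions of groups, were studied by Le Bars, L\'ecureux and Schillewaert. Section \ref{sec-oe} follows Furman \cite{furman1}, as streamlined in \cite{ms, bfs}, and then Kida \cite{kida-oer}. The main new steps are the use of recurrence on both sides of a coupling (Proposition \ref{prop-bdry}), automatic continuity (Proposition \ref{prop-cont}), and the argument of Section \ref{sec-disc}.

\section{Measures on the space of apartments}\label{sec-meas}

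In this section we fix notation, recall known facts, and construct the measures used later. Let $X$ be a building of dimension $d$. Let $\A$ be its model apartment, $\widetilde W$ the affine Weyl group, $L<\widetilde W$ the group of translations, and $W=\widetilde W/L$. The words {\it chamber} and {\it panel} refer to the spherical building $\partial X$ or to $\partial\A$. Let $\Delta$ be the set of chambers of $\partial X$. We write $\Opp(b)$ for the set of chambers opposite to $b$, and $\Res(\sigma)$ for the set of chambers containing a panel $\sigma$.

Fix an alcove $a$ of $\A$ and a chamber $u^+$ of $\partial\A$. The chamber $u^+$ determines the set $S$ of simple reflections of $W$ and the longest element $w_0$. Put $u^-=w_0u^+$. Fix a translation $t\in L$ pointing into the interior of $u^+$. The {\it positive side} of a wall is the side containing a sector in the direction $u^+$.

A {\it flat} is a type-preserving isomorphism $F$ from $\A$ onto an apartment of $X$. The space $\F$ of flats is locally compact for pointwise convergence, and $\widetilde W$ acts on it by precomposition. Put $F^\pm=F(u^\pm)$. We use the following standard facts \cite{ab, weiss, gkvw, kw}.

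\begin{enumerate}
\item[(B1)] Any two alcoves or chambers, or one of each, lie in a common apartment. The alcoves on which two flats agree form a convex set. If $F^+=F_1^+$, then for some $\tau\in L$ we have $F=F_1\tau$ on a sector in the direction $u^+$. Every pair of opposite chambers is $(F^+,F^-)$ for a flat $F$, which is unique up to $L$.
\item[(B2)] In the cone topology, $\Delta$ and the sets of panels of each type are compact and metrizable. The maps $F\mapsto F(u)$ are continuous, and opposition is an open relation. The projection $\pr_y b\in\Res(y)$ is continuous on the set of pairs $(b,y)$ such that the panel $y$ is opposite to a panel of $b$.
\item[(B3)] For a panel $\sigma$, the set $\Res(\sigma)$ is the boundary of a thick locally finite tree $T_\sigma$. If $\sigma'$ is opposite to $\sigma$, then the union of the apartments containing both is a product $T\times\mathbb R^{d-1}$, where $T$ is canonically identified with both $T_\sigma$ and $T_{\sigma'}$. The resulting isomorphism $T_\sigma\to T_{\sigma'}$, called a {\it perspectivity}, induces $\pr_{\sigma'}$ on $\Res(\sigma)$.
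\item[(B4)] A {\it projectivity} of $\sigma$ is a composition of perspectivities along a chain $\sigma=\sigma_0,\sigma_1,\dots,\sigma_n=\sigma$ of successively opposite panels. The projectivities form a subgroup of $\Aut(T_\sigma)$ which is $2$-transitive on $\Res(\sigma)$ (Knarr \cite{knarr}; see also \cite{leeb, kw}).
\item[(B5)] $\Aut(X)$ acts faithfully on $\Delta$.
\end{enumerate}

We denote by $\lambda_\sigma$ the visual measure class on $\partial T_\sigma=\Res(\sigma)$, that is, the class of the exit measure of the non-backtracking random walk. It has no atoms, has full support, and is preserved by isomorphisms of trees.

For a wall $H$ of $\A$ and a flat $F$, each codimension one face in $F(H)$ lies in $q_H+1\geq3$ alcoves, where $q_H$ depends only on the $\widetilde W$-orbit of $H$ \cite{park}. A wall {\it cuts} a set of alcoves if it separates two of its members. Let $C$ be a convex set of alcoves, and let $e\notin C$ be adjacent to $C$ across a wall $H$. The convex hull $C_1$ of $C\cup\{e\}$ is cut by $H$, by the walls cutting $C$, and by no others. Partial isometries extend to flats \cite[Theorem 5.73]{ab}. Hence each $F|_C$ has exactly $q_H$ extensions to $C_1$, distinguished by their values at $e$. It follows that there is a unique measure $\zeta$ on $\F$ such that
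\begin{equation}\label{eq-zeta}
\zeta\{F_1: F_1|_C=F|_C\}=\prod_{H\text{ cuts }C}q_H^{-1}
\end{equation}
for all flats $F$ and all finite non-empty convex sets $C$. It has full support and is invariant under $\widetilde W$ and under type-preserving automorphisms of $X$. Let $\nu$ be a probability measure on $\Delta$ in the class of the image of $\zeta$ under $F\mapsto F^+$. By $\widetilde W$-invariance, each of the maps $F\mapsto F(u)$ gives the same class. Sets of panels carry the images of this class.

For an alcove $e$ of $\A$, let $Q^\pm(e)$ be the intersection of the half-apartments that contain $e$ and a sector in the direction $u^\pm$. Put
\[O^\pm(F,e)=\{F_1^\pm: F_1\in\F,\ F_1(e)=F(e)\}.\]
This is a compact open subset of $\Delta$ that depends only on $e$ and $F(e)$. Let $\nu^\pm_{F,e}$ be the law of $F_1^\pm$ conditioned on $F_1(e)=F(e)$. Note that $O^\pm(F\tau,e)=O^\pm(F,\tau e)$ for $\tau\in L$.

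\begin{lem}\label{lem-prod}
The following assertions hold, as do those obtained by exchanging the signs and inverting $t$.
\begin{enumerate}
\item[(i)] The map $F_1\mapsto(F_1^+,F_1^-)$ is a homeomorphism of $\{F_1:F_1(e)=F(e)\}$ onto $O^+(F,e)\times O^-(F,e)$, carrying $\zeta$ to $\nu^+_{F,e}\times\nu^-_{F,e}$. On this set, $F_1^+$ and $F_1|_{Q^+(e)}$ determine each other.
\item[(ii)] If $e'\in Q^+(e)$, then $O^+(F,e')\subset O^+(F,e)$, and $\nu^+_{F,e'}$ is the normalized restriction of $\nu^+_{F,e}$.
\item[(iii)] The decreasing sets $O^+(F,t^ne)$, $n\in\mathbb Z$, form a neighbourhood basis of $F^+$, and their union is $\Opp(F^-)$.
\item[(iv)] The measures $\nu$ and $\nu^+_{F,e}$ are equivalent on $O^+(F,e)$.
\end{enumerate}
\end{lem}

\begin{proof}
The last sentence of (i) follows from (B1). Every wall cuts exactly one of $Q^+(e)$ and $Q^-(e)$. So \eqref{eq-zeta} shows that, given $F_1(e)$, the restrictions of $F_1$ to finite convex subsets of $Q^+(e)$ and $Q^-(e)$ containing $e$ are independent. Compactness now gives (i).

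In (ii) we have $e\in Q^-(e')$. Apply (i) at $e'$: every element of $O^+(F,e')$ is the positive end of a flat that agrees with $F$ at both $e$ and $e'$, and given $F_1(e')$, the end $F_1^+$ is independent of $F_1(e)$. This proves (ii). The convex hulls of $\{e,t^ne\}$, $n\geq 0$, exhaust $Q^+(e)$, which gives the first half of (iii). The second half follows from (B1).

For (iv), let $b\in O^+(F,e)\cap O^+(F_1,e_1)$. We may assume that $F^+=F_1^+=b$ and, after translating $F_1$ and $e_1$, that $F=F_1$ on a sector in the direction $u^+$. Choose $e'\in Q^+(e)\cap Q^+(e_1)$ in that sector. By (ii), the measures $\nu^+_{F,e}$ and $\nu^+_{F_1,e_1}$ are proportional on the neighbourhood $O^+(F,e')$ of $b$. Since $\nu$ is equivalent to a countable sum of such measures, (iv) follows.
\end{proof}

Conditional measure classes below are taken for any probability measure equivalent to $\zeta$.

\begin{lem}\label{lem-panel}
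\begin{enumerate}
\item[(i)] For every $c\in\Delta$, the set $\Opp(c)$ is $\nu$-conull. The law of $(F^+,F^-)$ is in the class of $\nu\times\nu$.
\item[(ii)] Let $s\in S$, and let $\sigma_0$ be the common panel of $u^+$ and $su^+$. Given the opposite panels $\sigma=F(\sigma_0)$ and $\sigma'=F(-\sigma_0)$, the conditional law of $(F^+,F(su^+))$ is in the class $\lambda_\sigma\times\lambda_\sigma$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $C$ be a strip between two consecutive walls parallel to $\sigma_0$. Its image under $F$ is an edge of the tree $T$ of (B3), times $\mathbb R^{d-1}$. By \eqref{eq-zeta}, given $F|_C$, the extensions across the successive parallel walls are chosen uniformly. So $F^+$ and $F(su^+)$ are the limits of independent non-backtracking walks leaving the two ends of this edge. Thus the conditional law in (ii) is equivalent to the restriction of $\lambda_\sigma\times\lambda_\sigma$ to a non-empty union of rectangles $B_1\times B_2$, each with $B_1\cup B_2=\partial T$.

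In particular, the conditional measures of $\nu$ on the sets $\Res(\sigma)$ have no atoms. A chamber not opposite to $c$ equals $\pr_\sigma c$ for one of its panels $\sigma$, so such chambers form a null set. Together with Lemma \ref{lem-prod}, this proves (i).

Since $F(su^+)=\pr_\sigma F^-$, assertion (i) shows that the conditional class in (ii) is a product $\alpha\times\beta$. A reflection of $\A$ in a wall parallel to $\sigma_0$ preserves $\zeta$ and exchanges the two coordinates, so $\alpha=\beta$. The description by rectangles then forces $\alpha=\lambda_\sigma$.
\end{proof}

\begin{lem}\label{lem-chain}
Let $\mathcal E$ be a conull set of ordered pairs of panels of opposite types. For a.e.\ $\sigma$, every projectivity of $\sigma$ is a limit in $\Aut(T_\sigma)$ of projectivities along chains whose consecutive pairs lie in $\mathcal E$.
\end{lem}

\begin{proof}
For a.e.\ $\sigma$ and each $n\geq 2$, such chains are conull among the closed chains of length $n$ at $\sigma$, and hence dense. By (B2), the projectivity depends continuously on the chain, for uniform convergence on $\partial T_\sigma$. This is the topology of $\Aut(T_\sigma)$.
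\end{proof}

We also need two lemmas on sequences of automorphisms.

\begin{lem}\label{lem-zoom}
Suppose that $\gamma_kFt^{n_k}\to F$, where the $\gamma_k$ are type-preserving automorphisms and $n_k\to+\infty$.
\begin{enumerate}
\item[(i)] We have $\gamma_kc\to F^-$ for every $c\in\Opp(F^+)$.
\item[(ii)] Let $f$ be a Borel map from $\Delta$ to a compact metric space. If $F$ lies outside a null set that depends only on $f$, then $f\circ\gamma_k^{-1}$ converges in measure to the constant $f(F^+)$.
\end{enumerate}
\end{lem}

\begin{proof}
For fixed $j$ and large $k$, we have $\gamma_kF(t^{n_k-j}a)=F(t^{-j}a)$. Therefore $\gamma_k$ carries $O^\pm(F,t^{n_k-j}a)$ onto $O^\pm(F,t^{-j}a)$, together with the measures on these sets. In (i), the chamber $c$ belongs to $O^-(F,t^{n_k-j}a)$ for large $k$, and the sets $O^-(F,t^{-j}a)$ shrink to $F^-$. For (ii), the martingale theorem and Lemma \ref{lem-prod} give
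\[\int \operatorname{dist}(f(b),f(F^+))\,d\nu^+_{F,t^na}(b)\to0\]
for a.e.\ $F$. Hence $f\circ\gamma_k^{-1}\to f(F^+)$ in measure on each $O^+(F,t^{-j}a)$. The union of these sets is conull.
\end{proof}

\begin{lem}\label{lem-equi}
Every sequence $(g_k)$ of type-preserving automorphisms has a subsequence that is uniformly equicontinuous on some non-empty open subset of $\Delta$.
\end{lem}

\begin{proof}
Fix an alcove $A$ of $X$. Choose flats $F_k$ and alcoves $e_k$ and $e_k'\in Q^-(e_k)$ with $F_k(e_k)=A$ and $F_k(e_k')=g_k^{-1}A$. There are finitely many alcoves modulo $L$. After translating and passing to a subsequence, we may thus assume that $e_k=e$ is constant. Then $O=O^+(F_k,e)$ does not depend on $k$.

For each $n\geq0$, the sets $O^+(F,t^ne)$ with $F(e)=A$ form a finite clopen partition of $O$. Let $b_1,b_2$ lie in one member of it. Let $E_i$ be the flat with $E_i^+=b_i$ that agrees with $F_k$ on $Q^-(e)$. Then $E_1$ and $E_2$ agree on $Q^-(t^ne)$, which contains $t^ne_k'$. So $g_kb_1$ and $g_kb_2$ both lie in $O^+(g_kE_1,t^ne_k')$, where $g_kE_1(e_k')=A$. By Lemma \ref{lem-prod} (iii) and compactness, the diameters of the sets $O^+(F,t^ne')$ with $F(e')=A$ tend to $0$ uniformly in $F$ and $e'$.
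\end{proof}

\section{Measure equivalence rigidity}\label{sec-me}

This section is devoted to the proof of Theorem \ref{thm-taut}. Objects attached to $X'$ carry a prime. Until the end of the proof, we assume that $\Gamma$ and $\Gamma'$ preserve types.

Let $\Gamma\times\Gamma'$ act on $\Omega\times\F$ and on $\Omega\times\Delta$, with $\Gamma'$ acting trivially on the second factor. The quotient
\[Y=(\Gamma\times\Gamma')\backslash(\Omega\times\F)\]
has finite measure $m(\Omega/\Gamma')\sum_A|\Gamma_A|^{-1}$, and $F\mapsto Ft$ induces a measure-preserving transformation of it. Let $v$ be a Borel map from $\Omega\times\F$ to a separable metric space. Apply Poincar\'e recurrence in $Y$ to the preimages of basic open sets under $(\omega,F)\mapsto(F,v(\omega,F))$. For a.e.\ $(\omega,F)$, we obtain $(\gamma_k,\gamma_k')\in\Gamma\times\Gamma'$ and $n_k\to+\infty$ such that
\begin{equation}\label{eq-rec}
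\gamma_kFt^{n_k}\to F,\qquad v(\omega_k,\gamma_kFt^{n_k})\to v(\omega,F),\qquad\text{where }\omega_k=(\gamma_k,\gamma_k')\omega.
\end{equation}
The same holds with $X$ and $X'$ exchanged.

\begin{lem}\label{lem-erg}
A bounded $(\Gamma\times\Gamma')$-invariant Borel function $h$ on $\Omega\times\Delta\times\Delta$ depends essentially only on $\omega$.
\end{lem}

\begin{proof}
View $h(\omega,F^+,F^-)$ as a $t$-invariant element of $L^2(Y)$. Let $\mathcal B_n$ be the $\sigma$-algebra on $Y$ of sets that depend only on $\omega$ and $F|_{Q^+(t^{-n}a)}$. These $\sigma$-algebras increase with $n\in\mathbb Z$, generate, and are shifted by $t$. The distance from $h$ to $L^2(\mathcal B_n)$ is therefore independent of $n$, and so it is zero. By Lemma \ref{lem-prod}, $h$ does not depend on $F^-$. By symmetry, it does not depend on $F^+$.
\end{proof}

\begin{prop}\label{prop-bdry}
There is an essentially unique Borel map $\Omega\times\Delta\to\Delta'$, $(\omega,b)\mapsto\varphi_\omega(b)$, such that $\varphi_{(\gamma,\gamma')\omega}=\gamma'\varphi_\omega\gamma^{-1}$ almost everywhere. For a.e.\ $\omega$, the essential range of $\varphi_\omega$ is $\Delta'$.
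\end{prop}

\begin{proof}
The action $\Gamma\act(\Delta,\nu)$ is amenable \cite{lec}. Indeed, consider the uniform measure on the alcoves within distance $n$ of $A$ in the convex hull of an alcove $A$ and a chamber $b$. By (B1), it is asymptotically independent of $A$ in $\ell^1$. Hence the action on $(\Omega/\Gamma')\times\Delta$ is amenable too, and there is an equivariant Borel map $\varphi\colon\Omega\times\Delta\to\Prob(\Delta')$ \cite[Section 4.3]{zimmer}. We show that every such map takes its values in the Dirac masses, and that its essential range contains them all. Uniqueness then follows by considering the average of two equivariant maps.

Let $R_\omega\subset\Prob(\Delta')$ be the essential range of $\varphi_\omega$. It is compact, depends measurably on $\omega$, and satisfies $R_{(\gamma,\gamma')\omega}=\gamma'R_\omega$. Apply \eqref{eq-rec} on the side of $X'$ to the map $\omega\mapsto R_\omega$. For a.e.\ $\omega$ and a.e.\ $F'\in\F'$, we get a sequence with $\gamma_k'F't'^{n_k}\to F'$ and $\gamma_k'R_\omega\to R_\omega$. Fix such an $\omega$ and some $\mu\in R_\omega$. By Lemma \ref{lem-panel} (i) and Fubini's theorem, $\mu(\Opp(F'^+))=1$ for a.e.\ $F'$. Then $\gamma_k'\mu\to\delta_{F'^-}$ by Lemma \ref{lem-zoom} (i), so $\delta_{F'^-}\in R_\omega$. As $\nu'$ has full support, $R_\omega$ contains every Dirac mass.

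Next apply \eqref{eq-rec} on the side of $X$ to the map $\omega\mapsto\varphi_\omega$, using the topology of convergence in measure. Put $g_k=\gamma_k'^{-1}$, so that $g_k\varphi_{\omega_k}=\varphi_\omega\gamma_k^{-1}$. For a.e.\ $(\omega,F)$, Lemma \ref{lem-zoom} (ii) gives, after passing to a subsequence,
\begin{equation}\label{eq-two}
\varphi_{\omega_k}(b)\to\varphi_\omega(b)\quad\text{and}\quad g_k\varphi_{\omega_k}(b)\to\varphi_\omega(F^+)\quad\text{for a.e.\ }b.
\end{equation}
Pass to a further subsequence as in Lemma \ref{lem-equi}. Given $\varepsilon>0$, there is a non-empty clopen set $O\subset\Delta'$ such that all the sets $g_kO$ have diameter less than $\varepsilon$. Since $R_\omega$ contains the Dirac masses at points of $O$, some $b$ satisfying \eqref{eq-two} has $\varphi_\omega(b)(O)>1-\varepsilon$. For large $k$, the measure $g_k\varphi_{\omega_k}(b)$ gives mass more than $1-\varepsilon$ to $g_kO$. Its limit $\varphi_\omega(F^+)$ thus gives mass at least $1-\varepsilon$ to a set of diameter at most $\varepsilon$. Hence $\varphi_\omega(F^+)$ is a Dirac mass.
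\end{proof}

\begin{prop}\label{prop-apt}
For a.e.\ $(\omega,F)$, there is $F'\in\F'$ with $F'^\pm=\varphi_\omega(F^\pm)$. The boundary of $F'(\A')$ contains $\varphi_\omega(F(u))$ for every chamber $u$ of $\partial\A$.
\end{prop}

\begin{proof}
By Lemma \ref{lem-erg}, the Weyl distance from $\varphi_\omega(F^+)$ to $\varphi_\omega(F^-)$ depends only on $\omega$. Opposition is open and $\varphi_\omega$ has full essential range, so this distance is $w_0'$. Thus $F'$ exists.

Apply \eqref{eq-rec} to the map $v$ that records $\varphi_\omega$ and all the chambers $\varphi_\omega(F(u))$. We obtain a sequence satisfying \eqref{eq-two} and
\begin{equation}\label{eq-fix}
\gamma_k'\varphi_\omega(F(u))\to\varphi_\omega(F(u))\quad\text{for all }u.
\end{equation}
In particular $\gamma_k'F'^\pm\to F'^\pm$. By Lemma \ref{lem-prod} (i), there are $\tau_k\in L'$ such that $F_k'=\gamma_k'F'\tau_k$ converges to $F'$. Put $e_k=\tau_k^{-1}a'$. By \eqref{eq-two}, for a.e.\ $b$ and all large $k$,
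\begin{equation}\label{eq-shadow}
\varphi_{\omega_k}(b)\in\gamma_k'O^+(F',a')=O^+(F_k',e_k).
\end{equation}

We claim that for each wall $H$ of $\A'$, the alcove $e_k$ is eventually on the negative side of $H$. Let $e^-$ and $e^+$ be adjacent alcoves on the negative and positive sides of $H$. By thickness, there is a flat $E$ with $E(e^-)=F'(e^-)$ and $E(e^+)\neq F'(e^+)$. Choose $b$ satisfying \eqref{eq-two} with $\varphi_\omega(b)\in O^+(E,e^+)$. For large $k$, the chamber $c=\varphi_{\omega_k}(b)$ lies in $O^+(E,e^+)$, and $F_k'$ agrees with $F'$ at $e^\pm$. By Lemma \ref{lem-prod}, there is a flat $E_1$ with
\[E_1^+=c,\qquad E_1^-=F_k'^-,\qquad E_1(e^-)=F_k'(e^-),\qquad E_1(e^+)=E(e^+).\]
By \eqref{eq-shadow}, there is a flat $E_2$ with the same ends and with $E_2(e_k)=F_k'(e_k)$. Both agree with $F_k'$ on a sector, so $E_1=E_2$. Thus $E_1$ and $F_k'$ agree on a convex set containing $e^-$ and $e_k$. If $e_k$ were on the positive side of $H$, this set would contain $e^+$, contrary to the choice of $E$. The claim follows.

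The claim means that $\tau_k$ eventually moves any bounded subset of $\A'$ into any given sector in the direction $u'^+$. Now let $c=\varphi_\omega(F(u))$. By (B1), there is a flat $F''$ that agrees with $F'$ on such a sector and satisfies $F''(u')=c$ for some $u'$. Then $\gamma_k'F''\tau_k\to F'$, so $\gamma_k'c\to F'(u')$. By \eqref{eq-fix}, $c=F'(u')$.
\end{proof}

We may therefore write
\begin{equation}\label{eq-pi}
\varphi_\omega(F(wu^+))=F'(\pi(w)u'^+),\qquad w\in W,
\end{equation}
for a map $\pi\colon W\to W'$. By Lemma \ref{lem-erg}, $\pi$ depends only on $\omega$.

\begin{prop}\label{prop-weyl}
For a.e.\ $\omega$, the map $\pi$ is an isomorphism of Coxeter systems.
\end{prop}

\begin{proof}
Precomposing $F$ with a lift of $w$ has the effect of precomposing $F'$ with a lift of $\pi(w)$. Since $\zeta$ is $\widetilde W$-invariant, $\pi$ is a homomorphism. Also $\pi(w_0)=w_0'$.

Identify $w$ with the chamber $wu^+$. The roots of $W$, viewed as half-apartments, are the left translates of the sets $D_s=\{w:\ell(sw)>\ell(w)\}$, $s\in S$. The complement of a root $D$ is $Dw_0$.

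Suppose that $\pi(s)\neq1$. By Lemma \ref{lem-panel} (ii), we can find opposite panels $\sigma,\sigma'$ and chambers $b_1,b_2,b_3\in\Res(\sigma)$ such that \eqref{eq-pi} holds for the flats through $\sigma'$ with $(F^+,F(su^+))=(b_i,b_j)$, for all $i\neq j$. Then $\varphi_\omega(b_2)$ and $\varphi_\omega(b_3)$ are distinct, and both are at Weyl distance $\pi(s)$ from $\varphi_\omega(b_1)$. So the flats attached to $(b_1,b_2)$ and $(b_1,b_3)$ are sent to distinct apartments. These two flats agree on the chambers in $D_s$, and the intersection of two distinct apartments lies in a root. Hence $\pi(D_s)\subset D'$ for a root $D'$ of $W'$. Multiplying on the right by $w_0$, we see that $D_s=\pi^{-1}(D')$.

The map $\pi$ is non-trivial. If it killed some element of $S$, then by irreducibility there would be non-commuting $r,s\in S$ with $\pi(r)=1\neq\pi(s)$. Then $rs\in D_s$ and $s\notin D_s$, although $\pi(rs)=\pi(s)$. This is impossible. So every root of $W$ is the preimage of a root of $W'$, and $\pi$ is injective.

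Exchanging $X$ and $X'$, we conclude that $W$ and $W'$ have the same order and the same number of roots. Thus $\pi$ is a bijection that induces a bijection on roots. It therefore preserves length, and $\pi(S)=S'$.
\end{proof}

\begin{prop}\label{prop-cont}
For a.e.\ $\omega$, the map $\varphi_\omega$ agrees almost everywhere with a continuous map.
\end{prop}

\begin{proof}
Fix $\omega$ and write $\varphi=\varphi_\omega$. By \eqref{eq-pi}, Proposition \ref{prop-weyl} and Lemma \ref{lem-panel}, the following two statements hold.
\begin{enumerate}
\item[(a)] For a.e.\ panel $\sigma$, there is a panel $\varphi(\sigma)$ such that $\varphi$ restricts to a $\lambda_\sigma$-a.e.\ defined map $f_\sigma\colon\Res(\sigma)\to\Res(\varphi(\sigma))$. Each fibre of $f_\sigma$ is null.
\item[(b)] For a.e.\ pair $(\sigma,y)$ of panels of opposite types, $\varphi(\sigma)$ and $\varphi(y)$ are opposite, and $f_y\circ\pr_y=\pr_{\varphi(y)}\circ f_\sigma$ holds $\lambda_\sigma$-a.e.
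\end{enumerate}

We first show that a.e.\ $f_\sigma$ has a continuous version. Consider the closed subgroup
\[M=\{(g,g')\in\Aut(T_\sigma)\times\Aut(T'_{\varphi(\sigma)}): f_\sigma\circ g=g'\circ f_\sigma\text{ a.e.}\}.\]
Its projection to $\Aut(T_\sigma)$ is proper. Indeed, suppose that $(g_n,g_n')\in M$ and $g_n\to g$. Then $g_n'f_\sigma=f_\sigma g_n\to f_\sigma g$ in measure, hence a.e.\ along a subsequence. By (a), $g_n'$ moves some triple of distinct ends to triples that converge to a triple of distinct ends. So this subsequence of $(g_n')$ is bounded.

The image of $M$ in $\Aut(T_\sigma)$ is thus closed. By (b) and Lemma \ref{lem-chain}, for a.e.\ $\sigma$ it contains all projectivities. By (B4), the locally compact group $M$ is transitive on $\Res(\sigma)$. An almost equivariant map on a homogeneous space agrees a.e.\ with an equivariant map \cite[Proposition B.5]{zimmer}, and the latter is continuous. We denote this continuous version of $f_\sigma$ by $\bar f_\sigma$.

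Now fix a minimal gallery $u^+=u_0,\dots,u_N=u^-$ in $\partial\A$. For $b_0\in\Delta$ and $b\in\Opp(b_0)$, put $p_i(b)=F(u_i)$, where $(F^+,F^-)=(b_0,b)$. The maps $p_i$ are continuous. We prove by induction on $i$ that for a.e.\ $b_0$, the map $\varphi\circ p_i$ has a continuous version $h_i$ on $\Opp(b_0)$. For $i=0$ the map is constant.

Let $i\geq1$. Let $\sigma(b)$ be the common panel of $p_{i-1}(b)$ and $p_i(b)$, and let $\sigma'(b)$ be the panel of $h_{i-1}(b)$ whose type corresponds to that of $\sigma(b)$ under $\pi$. Then $\sigma'$ is continuous, and $\sigma'(b)=\varphi(\sigma(b))$ a.e. The law of $F(u_i)$ is in the class of $\nu$. So by (b) and Fubini's theorem, for a.e.\ $b_0$ and a.e.\ panel $y$ of the opposite type,
\begin{equation}\label{eq-local}
\varphi(p_i(b))=\pr_{\sigma'(b)}\bar f_y(\pr_yp_i(b))\quad\text{for a.e.\ }b.
\end{equation}
Let $b_*\in\Opp(b_0)$ be arbitrary. Almost every $y$ is opposite to $\sigma(b_*)$. Since $\varphi$ has full essential range, $\varphi(y)$ is opposite to $\sigma'(b_*)$ for a set of $y$ of positive measure. Choose $y$ that has both properties and satisfies \eqref{eq-local}. By (B2), the right side of \eqref{eq-local} is continuous near $b_*$. These local versions patch together because $\nu$ has full support, which completes the induction.

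For $i=N$, we find that $\varphi$ has a continuous version on $\Opp(b_0)$ for a.e.\ $b_0$. These open sets cover $\Delta$ by Lemma \ref{lem-panel} (i).
\end{proof}

The following theorem of Leeb plays the role that Ivanov's theorem on the curve complex plays in \cite{kida-oer}.

\begin{thm}[Leeb \cite{leeb}]\label{thm-leeb}
Let $X$ and $X'$ be buildings in the sense of Section \ref{sec-int}. Every homeomorphism $\partial X\to\partial X'$ for the cone topologies that preserves the Tits metric is induced by a homothety $X\to X'$.
\end{thm}

\noindent{\it Proof of Theorem \ref{thm-taut}.} Replace each $\varphi_\omega$ by its continuous version. The same construction in the other direction gives continuous maps $\psi_\omega\colon\Delta'\to\Delta$. The composition $\chi_\omega=\psi_\omega\varphi_\omega$ depends only on the image $z$ of $\omega$ in $Z=\Omega/\Gamma'$, and $\chi_{\gamma z}=\gamma\chi_z\gamma^{-1}$.

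The space $Z\times\Gamma$, with the action $(\gamma_1,\gamma_2)(z,g)=(\gamma_1z,\gamma_2g\gamma_1^{-1})$, is an ME coupling of $\Gamma$ with itself. Both $(z,g,b)\mapsto g\chi_z(b)$ and $(z,g,b)\mapsto gb$ are equivariant. By the uniqueness in Proposition \ref{prop-bdry}, $\chi_z$ is the identity for a.e.\ $z$. By symmetry, $\varphi_\omega$ is a homeomorphism with inverse $\psi_\omega$.

For $s\in S$, the set of flats $F$ such that $\varphi_\omega(F^+)$ and $\varphi_\omega(F(su^+))$ share a panel of type $\pi(s)$ is closed and conull. It is therefore all of $\F$. The same applies to $\psi_\omega$. So $\varphi_\omega$ is an isomorphism of spherical buildings and a homeomorphism on chambers, and it defines a map $\partial X\to\partial X'$ as in Theorem \ref{thm-leeb}. The resulting homothety $\Phi(\omega)$ is simplicial, because the open alcoves of a thick building are the components of its set of manifold points.

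By (B5), the continuous map from $\Iso(X,X')$ to the space of maps $\Delta\to\Delta'$ is injective. Hence $\Phi$ is Borel and equivariant, and it is unique by Proposition \ref{prop-bdry}.

For general $\Gamma$ and $\Gamma'$, apply the above to their type-preserving subgroups, which are normal and of finite index. For $(\gamma,\gamma')\in\Gamma\times\Gamma'$, the map $\omega\mapsto\gamma'^{-1}\Phi((\gamma,\gamma')\omega)\gamma$ is again equivariant for these subgroups, so it equals $\Phi$. Finally, if $X\simeq X'$, then $\Gamma$ and $\Gamma'$ are lattices in the same locally compact group and hence are ME. \hfill$\square$

\section{Automorphism groups of exotic buildings}\label{sec-disc}

In this section we prove Theorem \ref{thm-disc}. We use the following two results.

\begin{thm}[\cite{pansu, zuk} in type $\tilde A_2$, Oppenheim \cite{opp} in general]\label{thm-T}
A cocompact lattice on a building has property {\rm (T)}.
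\end{thm}

\begin{thm}[Caprace--Monod \cite{cm}]\label{thm-cm}
If the automorphism group of a building $X$ is cocompact on $X$ and transitive on the chambers at infinity, then $X$ is a Bruhat--Tits building.
\end{thm}

Let $X$ be a building of dimension two, let $G$ be its group of type-preserving automorphisms, and let $\Gamma<G$ be a cocompact lattice. Then $G$ is unimodular. We write $\E$ for the integral against the $\widetilde W$-invariant probability measure on $\Gamma\backslash\F$ induced by $\zeta$. For a set $C$ of alcoves of $\A$, let $G(F,C)$ be the pointwise stabilizer of $F(C)$ in $G$.

\begin{prop}\label{prop-ent}
Suppose that for a.e.\ $F$, for every half-apartment $D\subset\A$ and every alcove $e$ adjacent to $D$, the group $G(F,D)$ fixes $F(e)$. Then $G$ is discrete.
\end{prop}

\begin{proof}
For a finite convex set $C$ containing $a$, put
\[I(C)=\E\log[G(F,a):G(F,C)].\]
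Take a special vertex as the origin of $\A$. Choose a convex polygon $B$ that contains $a$, has the origin in its interior, has its sides on walls, and has two sides parallel to each wall. We claim that
\begin{equation}\label{eq-sub}
I(nB)=o(n).
\end{equation}

For $D$ and $e$ as in the statement, let $D_R$ be the set of alcoves of $D$ within distance $R$ of $e$. As $R\to\infty$, the compact groups $G(F,D_R)$ decrease to $G(F,D)$. So the finite orbit $G(F,D_R)F(e)$ is eventually a single alcove. By dominated convergence,
\[\varepsilon(R)=\max_{D,e}\E\log|G(F,D_R)F(e)|\to0;\]
here there are only finitely many pairs $(D,e)$ modulo $\widetilde W$.

We pass from $nB$ to $(n+1)B$ by a number of steps that does not depend on $n$, each of which pushes one side out to the next parallel wall. Fix $R$ and let $n$ be large. All sides of the intermediate polygons are then long. In a step $C\subset C_1$, choose $e\in C_1\setminus C$ adjacent to the middle of the side being pushed. Then $C_1$ is the convex hull of $C\cup\{e\}$, and $C$ contains the corresponding set $D_R$. Thus
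\[[G(F,C):G(F,C_1)]=|G(F,C)F(e)|\leq|G(F,D_R)F(e)|.\]
It follows that $I((n+1)B)-I(nB)\to0$, which proves \eqref{eq-sub}.

Let $\Gamma$ act unitarily on $L^2(G)$ by conjugation. Let $\mathcal H$ be the Hilbert space of $\Gamma$-equivariant maps from the set of alcoves to $L^2(G)$, with $\|f\|^2=\E\|f(F(a))\|^2$. For each type of codimension one face, averaging over the alcoves that share a face of this type is an orthogonal projection of $\mathcal H$. Let $P$ be the mean of these three projections.

By the Iwahori--Hecke relations, $P^n$ is a convex combination of the operators that average over the alcoves at Weyl distance $w$, where $w\in\widetilde W$ and $\ell(w)\leq n$. Given $F(a)$, the alcove $F(wa)$ is uniformly distributed among the alcoves at Weyl distance $w$ from $F(a)$. Moreover, $wa\subset\kappa nB$ for a fixed integer $\kappa$.

Define $f\in\mathcal H$ by letting $f(A)$ be the indicator function of the stabilizer $G_A$. The Haar measures of the groups $G_A$ are bounded below by some $c>0$, so
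\[\langle f(A),f(A_1)\rangle\geq c\,[G_A:G_A\cap G_{A_1}]^{-1}\]
for all alcoves $A$ and $A_1$. Jensen's inequality and \eqref{eq-sub} give
\[\langle P^nf,f\rangle\geq c\exp(-I(\kappa nB))=\exp(-o(n)).\]
Hence the positive contraction $P$ has norm $1$. So there are unit vectors $f_j\in\mathcal H$ with $f_j(A)-f_j(A_1)\to0$ for adjacent alcoves, and therefore for all pairs of alcoves. Their values at a fixed alcove have norms bounded away from zero and are almost invariant under $\Gamma$. By Theorem \ref{thm-T}, there is a non-zero $\xi\in L^2(G)$ that is invariant under conjugation by $\Gamma$.

The function $g\mapsto\langle\xi(g^{-1}\,\cdot),\xi\rangle$ is continuous, vanishes at infinity, and is invariant under conjugation by $\Gamma$. So $G$ has a compact identity neighbourhood $U$ that is invariant under conjugation by $\Gamma$. Since $\Gamma$ is cocompact, each element of $U$ has bounded displacement on $X$, and thus acts trivially on $\Delta$. By (B5), $U=\{1\}$.
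\end{proof}

\begin{prop}\label{prop-trans}
If the hypothesis of Proposition \ref{prop-ent} fails, then $G$ is transitive on $\Delta$.
\end{prop}

\begin{proof}
Choose $D$ and $e$ such that $G(F,D)$ moves $F(e)$ with positive probability. Let $\pm\sigma_0$ be the two ends of the wall bounding $D$. Write $\sigma=F(\sigma_0)$ and $\sigma'=F(-\sigma_0)$, and let $T\times\mathbb R$ be as in (B3). The edges of $T_\sigma$ are the germs at infinity of half-strips pointing to $\sigma$. For such an edge $\epsilon$, let $K(\sigma,\epsilon)$ be the image in $\Aut(T_\sigma)$ of the group of all $g\in G$ that fix pointwise some half-strip representing $\epsilon$. Let $N_\sigma$ be the closed subgroup generated by all the $K(\sigma,\epsilon)$.

Let $C\subset\A$ be a strip between consecutive walls parallel to $\sigma_0$, and let $\epsilon$ be the edge given by $F(C)$. Choose a half-strip $C_0\subset C$ and a translation $\tau\in L$, both pointing to $\sigma_0$. Let $K_n(F)$ be the image of $G(F,\tau^nC_0)$ in $\Aut(T_\sigma)$. These compact groups increase with $n\in\mathbb Z$. Their union is $K(\sigma,\epsilon)$, and by compactness their intersection is the image of $G(F,C)$.

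Let $k_{n,R}(F)$ be the order of the permutation group that $K_n(F)$ induces on the $R$-neighbourhood of $\epsilon$. This is a bounded function on $\Gamma\backslash\F$, it increases with $n$, and $k_{n,R}(F)=k_{0,R}(F\tau^n)$. Its integral does not depend on $n$, so almost surely neither does the function. Consequently $K(\sigma,\epsilon)$ is the image of $G(F,C)$ for a.e.\ $F$. The same holds for $K(\sigma',\epsilon)$.

By Lemma \ref{lem-panel} (ii), for a.e.\ $(\sigma,\sigma')$ this applies to every edge of $T$. Hence the perspectivity carries $N_\sigma$ onto $N_{\sigma'}$. The elements of $G$ that preserve $T\times\mathbb R$ and act trivially on the factor $\mathbb R$ form a closed group acting properly on $T$. Its image in $\Aut(T)$ is closed, so every element of $N_\sigma$ is induced by such an element.

By the choice of $D$, the group $N_\sigma$ is non-trivial for a set of $\sigma$ of positive measure. By invariance under perspectivities, it is non-trivial for a.e.\ $\sigma$. By Lemma \ref{lem-chain}, for a.e.\ $\sigma$ it is normalized by all projectivities. These are $2$-transitive on $\partial T_\sigma$, so $N_\sigma$ is transitive on $\partial T_\sigma$.

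The group $N_\sigma$ is not compact. Otherwise its fixed points would form a non-empty subtree invariant under the projectivities. By $2$-transitivity this subtree would be all of $T_\sigma$, and $N_\sigma$ would be trivial. A closed non-compact group of automorphisms of a thick locally finite tree that is transitive on the ends is $2$-transitive on them \cite[Lemma 3.1.1]{bm}. Therefore every line of $T_\sigma$ is the axis of a hyperbolic element of $N_\sigma$.

Put $L_F=\{\tau\in L:F\tau\in GF\}$, which is a subgroup of $L$. We have shown that for a.e.\ $F$ it contains a non-zero translation perpendicular to $\sigma_0$. By the $\widetilde W$-invariance of $\zeta$, it also contains non-zero translations along all $W$-images of this direction. Since $W$ is irreducible, $L_F$ has finite index in $L$ for a.e.\ $F$.

Let $F$ and $F_1$ be two flats with this property and with $F^+=F_1^+$. After translating $F_1$, we may assume that they agree on a sector in the direction $u^+$. Choose $j>0$ and $g,g_1\in G$ with $gF=Ft^j$ and $g_1F_1=F_1t^j$. Then
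\[g_1^{-n}g^nF=g_1^{-n}Ft^{jn}\to F_1.\]
The action of $G$ on $\F$ is proper, so its orbits are closed and $F_1\in GF$. The same argument applies to flats with the same negative end. By Lemma \ref{lem-panel} (i) and Fubini's theorem, some set $GFL$ with $[L:L_F]<\infty$ is conull. It is a finite union of closed $G$-orbits, so it equals $\F$. Hence $G$ is transitive on $\Delta$.
\end{proof}

\noindent{\it Proof of Theorem \ref{thm-disc}.} An exotic building has dimension two. After passing to a subgroup of finite index, we may assume that the lattice preserves types. By Theorem \ref{thm-cm} and Proposition \ref{prop-trans}, the hypothesis of Proposition \ref{prop-ent} holds. So $G$ is discrete, and it has finite index in $\Aut(X)$. \hfill$\square$

\section{Orbit equivalence rigidity}\label{sec-oe}

We now prove the remaining theorems of Section \ref{sec-int}. In this section $G$ denotes the full group $\Aut(X)$. The following lemma is Furman's construction \cite{furman1}; see also \cite{ms, bfs}.

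\begin{lem}\label{lem-furman}
Let $\Gamma$ be a lattice on a building $X$, and let $(\Omega,m)$ be an ME coupling of $\Gamma$ with a discrete group $\Lambda$. Then there are a homomorphism $\rho\colon\Lambda\to G$ with finite kernel, whose image is a lattice on $X$, and a Borel map $\Psi\colon\Omega\to G$ such that
\[\Psi((\gamma,\lambda)\omega)=\gamma\Psi(\omega)\rho(\lambda)^{-1}\]
for all $(\gamma,\lambda)\in\Gamma\times\Lambda$ and a.e.\ $\omega$.
\end{lem}

\begin{proof}
The quotient of $\Omega\times\Omega$ by the diagonal action of $\Lambda$ is an ME coupling of $\Gamma$ with itself. Theorem \ref{thm-taut} gives a $\Lambda$-invariant map $\Phi\colon\Omega\times\Omega\to G$ with
\[\Phi(\gamma_1\omega_1,\gamma_2\omega_2)=\gamma_1\Phi(\omega_1,\omega_2)\gamma_2^{-1}.\]
The space $(\Omega\times(\Omega/\Gamma)\times\Omega)/\Lambda$ is another such coupling. Both $\Phi(\omega_1,\omega_2)\Phi(\omega_2,\omega_3)$ and $\Phi(\omega_1,\omega_3)$ define equivariant maps on it, so they agree a.e. For a.e.\ $\omega_3$, the map $\Psi=\Phi(\cdot,\omega_3)$ is thus $\Gamma$-equivariant and satisfies $\Phi(\omega_1,\omega_2)=\Psi(\omega_1)\Psi(\omega_2)^{-1}$ a.e. The $\Lambda$-invariance of $\Phi$ shows that $\Psi(\lambda\omega)^{-1}\Psi(\omega)$ is essentially a constant $\rho(\lambda)$. It follows that $\rho$ is a homomorphism.

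For a compact set $K\subset G$, we have
\[m(\Psi^{-1}(K))\leq m(\Omega/\Gamma)\,|\Gamma\cap KK^{-1}|<\infty.\]
Choose a set $D$ of positive measure inside a fundamental domain of $\Lambda$ such that $\Psi(D)$ is relatively compact. The translates $\lambda D$ with $\rho(\lambda)$ in a given compact set are disjoint and lie in a set of finite measure. There are therefore only finitely many of them. So $\ker\rho$ is finite and $\rho(\Lambda)$ is discrete.

Finally, $\Psi$ pushes the measure on $\Omega/\Lambda$ to a finite $\Gamma$-invariant measure on $G/\rho(\Lambda)$. Averaging its translates over $G/\Gamma$ gives a finite $G$-invariant measure. Hence $\rho(\Lambda)$ is a lattice.
\end{proof}

Theorem \ref{thm-me} follows, because a group is ME to its quotient by a finite normal subgroup, and lattices in the same group are ME.

\vspace{1em}
\noindent{\it Proof of Theorem \ref{thm-main}.} By Theorem \ref{thm-disc}, $G$ is countable and its lattices are its subgroups of finite index. The second assertion is thus a consequence of Lemma \ref{lem-furman}.

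Suppose that ergodic standard actions $\Gamma\act Z_1$ and $\Lambda\act Z_2$ are WOE. By \cite[Theorem 3.3]{furman2}, there is an ME coupling $(\Omega,m)$ with $\Omega/\Lambda\simeq Z_1$ and $\Omega/\Gamma\simeq Z_2$ equivariantly. If the actions are OE, we may also assume that $m(\Omega/\Lambda)=m(\Omega/\Gamma)$. Let $\rho$ and $\Psi$ be as in Lemma \ref{lem-furman}.

We now pass to a fibre, as in \cite{kida-oer}. Since $G$ is countable, $\Psi^{-1}(g_0)$ has positive measure for some $g_0$. Replacing $\Psi$ by $\Psi g_0^{-1}$ and $\rho$ by $g_0\rho g_0^{-1}$, we may assume that $g_0=1$. Put
\[N=\ker\rho,\qquad\Lambda_1=\rho(\Lambda),\qquad\Gamma_0=\Gamma\cap\Lambda_1,\qquad Z_0=\Psi^{-1}(1)/N.\]
The group $\Gamma_0$ has finite index in both $\Gamma$ and $\Lambda_1$. It acts on $Z_0$ by $\gamma\cdot\omega=(\gamma,\lambda)\omega$, where $\rho(\lambda)=\gamma$.

The map $\Psi$ induces a $\Gamma$-equivariant map $Z_1\to G/\Lambda_1$. By ergodicity, its essential image is the orbit of the trivial coset. The stabilizer of this coset is $\Gamma_0$, and the fibre over it is $Z_0$ with the action just defined. So $\Gamma\act Z_1$ is induced from $\Gamma_0\act Z_0$. In the same way, $\Psi$ induces a $\Lambda_1$-equivariant map $Z_2/N\to\Gamma\backslash G$, with the same stabilizer, the same fibre and the same action on the fibre. So $\Lambda_1\act Z_2/N$ is also induced from $\Gamma_0\act Z_0$. The two given actions are therefore virtually conjugate. \hfill$\square$

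\vspace{1em}
\noindent{\it Proof of Theorem \ref{thm-aper}.} We keep the notation of the preceding proof. Aperiodicity gives $\Gamma_0=\Gamma$. Counting fibres of $\Psi$, we obtain
\[m(\Omega/\Lambda)=\frac{m(\Psi^{-1}(1))}{|N|},\qquad m(\Omega/\Gamma)=[\Lambda_1:\Gamma]\,m(\Psi^{-1}(1)).\]
These two numbers are equal, so $N$ is trivial and $\Lambda_1=\Gamma$. Both actions are then conjugate to $\Gamma\act Z_0$. \hfill$\square$

\begin{cor}
Let $\Gamma$ be a cocompact lattice on an exotic building.
\begin{enumerate}
\item[(i)] If the building has type $\tilde A_2$, then $\Gamma$ is not ME to any discrete group that is linear over a field.
\item[(ii)] If $\Gamma$ is not residually finite, then it is not ME to any residually finite group.
\end{enumerate}
\end{cor}

\begin{proof}
Let $\Lambda$ be ME to $\Gamma$. By Theorem \ref{thm-main}, $\Lambda$ is finitely generated, so it is residually finite if it is linear. If $\Lambda$ is residually finite, then some subgroup of finite index meets the finite normal subgroup of Theorem \ref{thm-main} trivially. Hence $\Lambda$ and $\Gamma$ have isomorphic subgroups of finite index. This proves (ii). It also proves (i), since cocompact lattices on exotic $\tilde A_2$-buildings are not linear \cite{bcl}.
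\end{proof}

\begin{rem}
Lattices that are not residually finite were constructed in type $\tilde C_2$ by Titz Mite and Witzel \cite{tw}. Note also that Gaboriau's proportionality theorem for $\ell^2$-Betti numbers \cite{gab} cannot distinguish cocompact lattices on two-dimensional buildings, since for each of them only the second $\ell^2$-Betti number is non-zero. Theorem \ref{thm-taut} distinguishes them whenever the buildings are not isomorphic.
\end{rem}

\end{document}
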